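# Singularities, Lax degeneracies and invariant tori of the pentagram map on convex polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pentagram map $T$ is a discrete integrable system on the space $\mathcal C_n$ of projective classes of convex $n$-gons. Almost all of its orbits are known to be quasiperiodic, and we show that all of them are. $\mathcal C_n$ carries an analytic torus action commuting with $T$, with one circle for each spectral gap of a $3\times3$ Lax matrix. The rank of the action drops by $k$ exactly where $k$ gaps close into degenerate eigenvalues, and these singularities are all elliptic. There are global analytic coordinates identifying $\mathcal C_n$ with $\mathbb C^{n-4}$ for $n$ odd, and with $\mathbb C^{n-5}\times\mathbb R^2$ for $n$ even. In them $T$ (respectively $T^2$) rotates each complex coordinate through a conserved angle.

Every orbit of convex polygons in the plane is a quasiperiodic motion composed with the powers of a single projective transformation. This establishes, in a precise form, Schwartz's 1992 conjecture on the way the polygons collapse.

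## 1 Introduction

The pentagram map is one of the most elementary examples of a discrete integrable system. It acts on labelled polygons $P=(v_k)$, $k\in\mathbb Z/n$, in the real projective plane, by intersecting consecutive short diagonals:
$$T(P)_k=v_{k-1}v_{k+1}\cap v_kv_{k+2}.\tag{1.1}$$
We take $n\ge5$, and let $\mathcal P_n$ denote the set of polygons which are strictly convex in some affine chart. $T$ preserves $\mathcal P_n$ and commutes with the free action of the projective group $SL_3(\mathbb R)$. It therefore acts on $\mathcal C_n=\mathcal P_n/SL_3(\mathbb R)$. Throughout, analytic means real analytic, and
$$(d,e)=\begin{cases}(n-4,\,1),&n\text{ odd},\\(n-5,\,2),&n\text{ even}.\end{cases}\tag{1.2}$$

The map was introduced by Schwartz [14]. He proved that the iterates of a convex polygon shrink to a point, and conjectured that they do so asymptotically as they would under a projective transformation. Later he showed that almost every point of $\mathcal C_n$ is recurrent [15], and constructed the integrals of motion [16]. Integrability was proved by Ovsienko, Schwartz and Tabachnikov [11, 12] and by Soloviev [17] (see also Weinreich [18]). According to [12], almost every orbit in $\mathcal C_n$ lies on a finite union of $d$-dimensional tori, on which the motion is quasiperiodic. Glick [5] determined the point of collapse.

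These integrability theorems leave out the singular level sets. In a general integrable system such sets may contain hyperbolic or focus-focus points, and with them orbits which are not even recurrent. Foxman and Robbins [4] determined the singularities of the periodic Toda chain by identifying them with eigenvalue degeneracies of its Lax matrices. They related the loss of rank to the commutant of the Lax matrix, and used the degenerate $2\times2$ blocks as transverse coordinates. Global Birkhoff coordinates for that chain were found by Henrici and Kappeler [6]. For the general relation between singularities and singular spectral curves see Izosimov [7], who also used convexity to analyse the spectral curves of fixed points of $T$ [8].

Here we carry the idea of [4] over to the pentagram map, and obtain a description of every convex orbit. The Lax matrix is not symmetric, and convexity has to take the place of symmetry. In Section 2 we write it as a product of homologies and separate off one eigenvalue by the Perron–Frobenius theorem. In Section 3 we show that the other two can become degenerate in only $d$ ways in the relevant part of the spectrum. The argument is a count of real ovals, similar in spirit to the theory of Harnack curves for dimers [10].

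In Section 4 we attach a periodic flow to each possible degeneracy, by the factorisation method [13]. In Section 5 the singularities of the resulting torus action are identified with the degeneracies, and the action is linearised globally. This gives the main result, Theorem 5.2. Averaging over a torus is a standard route to local normal forms (see Zung [19]), and convexity again makes it global. Section 6 treats the collapse of polygons in the plane. The proofs do not rely on the earlier integrability theorems.

## 2 Lax matrices

Lift the vertices to column vectors $V_k\in\mathbb R^3$ so that $[ijk]=\det(V_i,V_j,V_k)$ is positive for $i,j,k$ in cyclic order. Let $K$ be the convex cone which they generate. By Cramer's rule,
$$\alpha_kV_k-\beta_kV_{k+1}+\gamma_kV_{k+2}-\delta_kV_{k+3}=0,\tag{2.1}$$
where
$$\alpha_k=[k+1,k+2,k+3],\quad\beta_k=[k,k+2,k+3],\quad\gamma_k=[k,k+1,k+3],\quad\delta_k=[k,k+1,k+2].$$
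The product
$$F=\prod_k\frac{\beta_k\gamma_k}{\alpha_k\delta_k}\tag{2.2}$$
is a function on $\mathcal C_n$. Let $P_0$ be the regular polygon, with $V_k=(1,\cos k\tau,\sin k\tau)^t$ and $\tau=2\pi/n$. Its coefficients are proportional to $(1,a,a,1)$, where $a=1+2\cos\tau>1$.

The function $F$, and the fact that it is proper, are due to Schwartz [14, 15]. We need a little more, which comes from positive coordinates of the kind used in [3, 2].

**Proposition 2.1.** *There are analytic coordinates $\mathcal C_n\cong\mathbb R^{2n-8}$ in which $\log F$ has a positive definite Hessian everywhere. Its minimum is attained at $P_0$. In particular, $F$ is proper and $F\ge a^{2n}>1$.*

*Proof.* We may take $V_0=(0,0,1)^t$, $V_1=(0,-1,0)^t$ and $V_k=(1,x_k,y_k)^t$ for $2\le k\le n-1$, with $x_2=y_2=0$. For $2\le k\le n-2$, write
$$x_{k+1}-x_k=\xi_k,\qquad y_{k+1}-y_k=\xi_k(\eta_2+\dots+\eta_k).$$
For increasing indices $i,j,k\ge2$ we have $[01k]=1$, $[0jk]=x_k-x_j$, $[1jk]=y_k-y_j$ and
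$$[ijk]=\sum_{i\le r<j\le s<k}\xi_r\xi_s(\eta_{r+1}+\dots+\eta_s).$$
So convexity is equivalent to positivity of all the $\xi_k$ and $\eta_k$. The remaining projective freedom is removed by setting $\xi_2=\eta_2=1$. We use the logarithms of the other $\xi_k,\eta_k$ as coordinates.

Each bracket is a polynomial with positive coefficients, and the $\alpha_k$ and $\delta_k$ are monomials. The logarithm of such a polynomial is convex in our coordinates. Its Hessian annihilates a vector only if all of its monomials have the same logarithmic derivative along that vector. For $1\le k\le n-4$, $\gamma_k$ is a monomial times
$$\xi_{k+1}\eta_{k+1}+\xi_{k+2}\eta_{k+1}+\xi_{k+2}\eta_{k+2}.$$
A null vector of the Hessian of $\log F$ therefore changes all the $\log\xi_k$ equally, and all the $\log\eta_k$ equally. Hence it is zero.

Cyclic relabelling preserves $F$ and fixes the class of $P_0$. It fixes no nonzero tangent vector there, since the cyclically symmetric deformations of $P_0$ are combinations of dilations and rotations. Thus $P_0$ is a critical point. Finally, a convex function with a strict minimum is proper. ∎

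Let $f_k$ be the row vector with $f_kV_{k\pm1}=0$ and $f_kV_k=1$. It represents the short diagonal $v_{k-1}v_{k+1}$, and $f_kV_j<0$ for all other $j$. Put
$$\pi_k=V_kf_k,\qquad h_k(\lambda)=I+(\lambda-1)\pi_k.\tag{2.3}$$
Thus $h_k$ is the homology which multiplies $V_k$ by $\lambda$ and fixes the diagonal pointwise. It does not depend on the lifts. Our Lax matrices are
$$M_k(\lambda)=h_kh_{k+1}\cdots h_{k+n-1},\qquad N_k(\lambda)=\frac{M_k(\lambda)-I}{\lambda-1}.\tag{2.4}$$
They are polynomials in $\lambda$, and satisfy
$$N_kh_k=h_kN_{k+1},\qquad\det M_k=\lambda^n,\qquad N_k(1)=G:=\sum_j\pi_j.\tag{2.5}$$
We omit the index $k$ when it is immaterial. We note that $nI-G$ is Glick's operator [5], which was recognised as the derivative of a monodromy by Aboud and Izosimov [1].

**Proposition 2.2.** *$T$ preserves the characteristic polynomial of $M(\lambda)$ and the matrix $G$.*

*Proof.* Let $W_k$ lift the vertex (1.1), so that $f_kW_k=f_{k+1}W_k=0$. We mark objects belonging to $T(P)$ with a tilde. Let $h_k'$ be the homology which multiplies $W_k$ by $\lambda$ and fixes $\ker f_{k-1}$. Let $h_k''$ be the one which multiplies $W_{k-1}$ by $\lambda$ and fixes $\ker f_{k+1}$.

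In the basis $V_k,W_k,W_{k-1}$, the matrices $h_k,h_k',h_k''$ are diagonal, with product $\lambda I$. The same is true of $\tilde h_k,h_{k+1}',h_k''$ in the basis $W_k,W_{k+1},W_{k-1}$. Therefore $h_k'h_k=\lambda(h_k'')^{-1}=\tilde h_kh_{k+1}'$, and
$$\tilde N_k=h_k'N_k(h_k')^{-1}=(h_k'')^{-1}N_{k+1}h_k''.\tag{2.6}$$
Both claims follow, as $h_k'(1)=I$. ∎

**Proposition 2.3.** *For every $\lambda>0$, $N_k(\lambda)$ has a simple real eigenvalue $\mu_0(\lambda)$, analytic in $\lambda$ and $P$. Its eigenvector $p_k$ lies in the interior of $K$, and its left eigenvector is positive on $K\setminus\{0\}$. The eigenvalue $w_0=1+(\lambda-1)\mu_0$ of $M$ has strictly largest modulus if $\lambda<1$, and strictly smallest modulus if $\lambda>1$. The eigenvalue $\mu_0(1)$ of $G$ has strictly smallest real part.*

*Proof.* Let $V:\mathbb R^n\to\mathbb R^3$ have columns $V_j$, and let $0<\lambda<1$. The formula $h_kV_j=V_j+(\lambda-1)(f_kV_j)V_k$ gives $h_kV=V\hat h_k$, where $\hat h_k$ is a nonnegative matrix with positive diagonal. Its $(k,j)$ entry is positive whenever $j\neq k\pm1$.

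The complement of the $n$-cycle is a connected graph for $n\ge5$. So the product $\hat M$ of the $\hat h_k$ is primitive, and the Perron–Frobenius theorem applies to it. Since $MV=V\hat M$ and $V$ is onto, the characteristic polynomial of $M$ divides that of $\hat M$. The map $V$ takes the positive eigenvector of $\hat M$ to an interior point of $K$, so the Perron root is an eigenvalue of $M$. The corresponding left eigenvector of $M$ pulls back to a left Perron vector of $\hat M$. This proves the claims for $\lambda<1$.

For $\lambda>1$, apply the same argument to $M^{-1}$, which is a product of the matrices $h_k(1/\lambda)$. For $\lambda=1$, apply it to $2I-G$. In each case, pairing with the left eigenvector shows that $p_k$ is the only eigenvector in the interior of $K$. The three cases therefore fit together analytically. ∎

Let $E$ be the invariant plane complementary to $p_k$, and let $N^E$, $M^E$ be the restrictions to it. To study them we pass to a difference equation, which is the Lax operator of [9]. Let $\ell_k$ be row vectors with $\ell_{k+1}=\ell_kh_k$, and put
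$$z=\sqrt\lambda,\qquad\psi_k=z^{-k}\ell_kV_k.$$
The values of $\ell_{k+2}$ on $V_k,\dots,V_{k+3}$ are $z^{k+2}(\psi_k,z\psi_{k+1},\psi_{k+2},z\psi_{k+3})$. So (2.1) gives
$$\alpha_k\psi_k-z\beta_k\psi_{k+1}+\gamma_k\psi_{k+2}-z\delta_k\psi_{k+3}=0.\tag{2.7}$$
All solutions of (2.7) arise in this way, and its monodromy is $z^{-n}M$, acting on row vectors.

Consider the two-dimensional space of solutions with $\ell_kp_k=0$. Expand $p_{k+1}$ in the basis $V_k,V_{k+1},V_{k+2}$. The first and last coefficients are positive, because $p_{k+1}$ is interior to $K$. Applying $\ell_{k+1}$, we obtain an $n$-periodic second-order equation
$$\psi_{k+2}=s_k\psi_{k+1}-t_k\psi_k,\qquad t_k>0.\tag{2.8}$$
Its coefficients are continuous in $\lambda$ and $P$, and its monodromy is the dual of $z^{-n}M^E$.

**Proposition 2.4.** *As $\lambda\to0$ and $\lambda\to\infty$, equation (2.8) tends to*
$$\alpha_k\psi_k+\gamma_k\psi_{k+2}=0\qquad\text{and}\qquad\beta_k\psi_{k+1}+\delta_k\psi_{k+3}=0\tag{2.9}$$
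*respectively. The function $w_0$ is holomorphic and nonzero near the arc $[0,\infty]$ of the Riemann sphere, and $w_0(0)/w_0(\infty)=F$. It is not a rational function.*

*Proof.* Let $\sigma$ denote the shift $k\mapsto k+1$. We factorise the operator in (2.7) as $(1-zu_k\sigma)(\alpha_k+b_k\sigma+c_k\sigma^2)$. The conditions on the periodic sequences $b,c,u$ are
$$b_k-zu_k\alpha_{k+1}=-z\beta_k,\qquad c_k-zu_kb_{k+1}=\gamma_k,\qquad u_kc_{k+1}=\delta_k.$$
By the implicit function theorem they have a solution for small $z$, equal to $(0,\gamma_k,\delta_k/\gamma_{k+1})$ at $z=0$.

The second-order factor has bounded monodromy, while the first-order factor has multiplier $z^{-n}\prod u_k^{-1}$. So the second-order factor is (2.8), and $w_0(0)=\prod\gamma_k/\delta_k$. The other two eigenvalues of $M(0)$ vanish, so $w_0$ is a simple root, holomorphic at $0$. Reversing the labels and replacing $z$ by $1/z$ gives the statements at infinity, with $w_0(\infty)=\prod\alpha_k/\beta_k$.

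Eigenvalues of $M$ are finite and nonzero for $\lambda\neq0,\infty$. If $w_0$ were rational, it would have no zeros or poles and would be constant. This contradicts $F>1$. ∎

It follows from Propositions 2.2 and 2.4 that $T$ preserves $F$.

## 3 Spectral gaps

Since $\pi_k\pi_{k\pm1}=0$, the trace of $M$ has degree at most $n/2$ in $\lambda$. Likewise, the trace of $M^{-1}$ has degree at most $n/2$ in $1/\lambda$. Substitute these bounds and $\det M=\lambda^n$ into the formula for the discriminant of a cubic. We find that the discriminant of the characteristic polynomial of $M$ contains only the powers $\lambda^n,\dots,\lambda^{3n}$. Hence
$$D(\lambda)=\lambda^{-n}\operatorname{disc}N(\lambda)=\lambda^{-n}(\lambda-1)^{-6}\operatorname{disc}M(\lambda)\tag{3.1}$$
is a polynomial of degree at most $2n-6$. We count any deficit in its degree as a zero at infinity. For $\lambda>0$, $D$ has the sign of the discriminant of $N^E$.

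We shall locate the zeros of $D$ using the rotation number of (2.8). Since $t_k>0$, there is a complex solution whose argument increases by an angle in $(0,\pi)$ at every step. Let $\pi r(\lambda)$ be the mean increase per period. Thus $r$ is the translation number of a lift of the monodromy $A$, acting on directions in the plane. We use three standard facts.

1. $r$ is continuous in the coefficients.
2. $r$ is an integer if and only if $A$ has real eigenvalues.
3. If $A$ has nonreal eigenvalues, the sign of $\det(u,Au)$ is independent of $u\ne0$. We call it the *sense* of $A$. Near a monodromy $A_*$ with real eigenvalues, the sign of $r(A)-r(A_*)$ for such $A$ is a fixed multiple of this sense.

From (2.9), $r(0)=r(\infty)=n/2$. Also $r(1)=2$, since for $\lambda=1$ the complex solution is the polygon itself, winding once about $p_k$. Therefore
$$\rho(\lambda)=\operatorname{sgn}(\lambda-1)\,(r(\lambda)-2)\tag{3.2}$$
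is continuous on $[0,\infty]$, and runs from $-\nu$ to $\nu$, where $\nu=n/2-2$. For $\lambda>0$, it is an integer exactly when $D(\lambda)\ge0$ or $\lambda=1$. In particular $D\not\equiv0$. We note that there are exactly $d$ integers $m$ with $|m|<\nu$.

**Theorem 3.1.** *The set $\{\lambda>0:D(\lambda)\ge0\}$ has exactly $d$ compact components. Label them $J_m$, $|m|<\nu$, in increasing order. Then $\rho=m$ on $J_m$, and one of the following holds:*

*(i) $J_m$ is an interval whose two ends are simple zeros of $D$, with no zeros between them;*

*(ii) $J_m$ is a single point, which is a double zero of $D$, and at which $N^E$ is a scalar.*

*The point $\lambda=1$ lies to the right of $J_m$ for $m<0$, and to the left of $J_m$ for $m>0$.*

We call the $J_m$ the *gaps*, *open* in case (i) and *closed* in case (ii). We note that $J_0$ need not contain the point $1$.

*Proof.* Fix $m$ with $|m|<\nu$. The set $\rho^{-1}(m)$ has finitely many components. At least one of them, $J_m$ say, has $\rho<m$ immediately to its left and $\rho>m$ immediately to its right.

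Suppose that $J_m$ is a single point $\lambda_*$. Then $D(\lambda_*)\le0$. If $N^E(\lambda_*)$ were not a scalar, the form $\det(u,N^E(\lambda_*)u)$ would be semidefinite and nonzero. All nearby matrices with nonreal eigenvalues would then have the same sense. The sense of $M^E=I+(\lambda-1)N^E$ is that of $N^E$ multiplied by $\operatorname{sgn}(\lambda-1)$. By fact 3 and (3.2), $\rho-m$ could not change sign at $\lambda_*$, whether or not $\lambda_*=1$. So $N^E(\lambda_*)$ is a scalar, and $D(\lambda_*)=0$.

In all cases, then, $J_m$ is a compact component of $\{\lambda>0:D\ge0\}$. Any such component contains a positive even number of zeros of $D$, counted with multiplicity. For $n$ odd, the $J_m$ thus account for at least $2d=2n-8$ zeros.

For $n$ even, they account for at least $2n-10$, and there is a further zero at each end of the arc $[0,\infty]$. Indeed, the monodromy of the first equation in (2.9) has real eigenvalues. $D(0)$ is a positive multiple of the square of their difference. So either $D(0)=0$, or else $D>0$ on an initial interval which ends at a zero. The same applies at infinity. Again we have found at least $2n-8$ zeros on $[0,\infty]$.

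There is also a zero of $D$ off this arc. Otherwise the three eigenvalues of $M$ would be single-valued on its simply connected complement. Then $w_0$ would extend holomorphically to the sphere, contrary to Proposition 2.4.

At most one of the $2n-6$ zeros is now unaccounted for. A further compact component, or further zeros within some $J_m$, would require two. This proves the count and the alternative (i), (ii). It also shows that $\rho^{-1}(m)=J_m$ for $m\neq0$, and that $\rho^{-1}(0)=J_0\cup\{1\}$. The ordering follows from the continuity of $\rho$. ∎

## 4 Periodic Lax flows

Choose discs $U_m\supset J_m$, symmetric about the real axis and with disjoint closures, such that $U_0$ also contains $1$. Take them to be thin neighbourhoods of real intervals. We may then assume that $\mu_0$ continues as a simple eigenvalue on each closed disc, that the zeros of $D$ there are those in $J_m$, and that $0$ lies outside. The same discs serve for all nearby polygons, because the inequalities $\rho<m$ and $\rho>m$ persist at the two real points of $\partial U_m$.

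Let $\Pi_k(\lambda)$ be the spectral projector of $N_k$ for $\mu_0$. The other two eigenvalues $\mu_\pm$ are distinct on $\partial U_m$. They are single-valued there, since $U_m$ contains two zeros of $D$. Let $\mu_+$ be the one with positive imaginary part at the right-hand real point, and define
$$S_k=\frac{2N_k-(\mu_++\mu_-)I}{\mu_+-\mu_-}\,(I-\Pi_k),\qquad A_k=\frac12\oint_{\partial U_m}S_k(\lambda)\,\frac{d\lambda}{\lambda-1}.\tag{4.1}$$
The matrix $S_k$ has eigenvalues $0,\pm1$, and
$$S_kh_k=h_kS_{k+1},\qquad S_k(\bar\lambda)=-\overline{S_k(\lambda)}.\tag{4.2}$$
The second relation shows that $A_k$ is real. By Cauchy's theorem it does not depend on the choice of disc. So
$$\dot V_k=A_kV_k\tag{4.3}$$
defines an analytic, projectively invariant vector field $X_m$ on $\mathcal P_n$.

**Proposition 4.1.** *The $X_m$ are complete, commute with each other, and are preserved by $T$. They define an action $\varphi_\theta$, $\theta\in\mathbb R^d$, which conserves $G$ and the characteristic polynomial of $M$. The action is trivial on $\mathcal P_n$ for $\theta\in2\mathbb Z^d$, and trivial on $\mathcal C_n$ for $\theta\in\mathbb Z^d$.*

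*Proof.* First, (4.3) implies that
$$\dot f_k=-f_kA_{k+1}.\tag{4.4}$$
To see this, it suffices to check that $f_k(A_j-A_{k+1})V_j=0$ for $j=k-1,k,k+1$, since these are the derivatives of the conditions defining $f_k$. The case $j=k+1$ is trivial. For the other two, let $H=h_j\cdots h_k$. Then $S_j=HS_{k+1}H^{-1}$, $f_kH=\lambda f_k$ and $HV_j=\lambda V_j$. So $f_kS_jV_j=f_kS_{k+1}V_j$, as required.

For $\lambda\notin\partial U_m$, put
$$B_k(\lambda)=\frac12\oint_{\partial U_m}S_k(\lambda')\,\frac{(\lambda-1)\,d\lambda'}{(\lambda'-1)(\lambda'-\lambda)}.$$
This is holomorphic off the contour, including at infinity, and vanishes at $\lambda=1$. Its boundary values satisfy $B_k^{\rm in}-B_k^{\rm out}=\pi iS_k$. From (4.2),
$$h_k(\lambda)S_{k+1}(\lambda')-S_k(\lambda')h_k(\lambda)=(\lambda-\lambda')\big(\pi_kS_{k+1}(\lambda')-S_k(\lambda')\pi_k\big).$$
Together with (4.3) and (4.4), this gives the Lax equation
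$$\dot h_k=h_kB_{k+1}-B_kh_k.\tag{4.5}$$

Let $g_k$ solve $\dot g_k=g_kB_k$, starting from $I$. Then the homologies at time $t$ are $g_k^{-1}h_kg_{k+1}$, where $h_k$ refers to the initial polygon. The Lax matrix at time $t$ is $g_k^{-1}N_kg_k$. Hence its characteristic polynomial is conserved, and so is $G$, since $g_k(1)=I$. In particular $F$ is conserved. As $F$ is proper, the flow is complete on $\mathcal C_n$. By invariance it is complete on $\mathcal P_n$.

On the contour, $Q=g_k^{\rm in}(g_k^{\rm out})^{-1}$ satisfies $\dot Q=\pi iS_kQ$, where $S_k$ refers to the initial polygon. Now compose the flows of the $X_m$ in any order, for total times $\theta_m$. The product of the corresponding matrices is again denoted by $g_k$. It is holomorphic and invertible on the sphere cut along the contours, and satisfies
$$g_k(1)=I,\qquad g_k^{\rm in}=e^{\pi i\theta_mS_k}g_k^{\rm out}\quad\text{on }\partial U_m.\tag{4.6}$$
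By Liouville's theorem, (4.6) has at most one such solution. The order is therefore immaterial, and the flows commute.

If $\theta\in2\mathbb Z^d$, there are no jumps and $g_k=I$. If $\theta\in\mathbb Z^d$, each jump is $I$ or $2\Pi_k-I$, and so extends holomorphically and invertibly to its disc. After dividing by it inside the disc, we find that $g_k$ is a constant $C_k$ outside the discs. The new homologies are $C_k^{-1}h_kC_{k+1}$. Evaluating these at $\lambda=1$ shows that $C_k$ is independent of $k$. So the new polygon is projectively equivalent to the old one.

It remains to treat $T$. By Proposition 2.2, $P$ and $T(P)$ have the same gaps, and by (2.6), $\tilde S_k=(h_k'')^{-1}S_{k+1}h_k''$. We have
$$h_k''W_k=h_{k+1}W_k=W_k,\qquad f_kh_k''=f_k,\qquad f_{k+1}h_k''=f_{k+1}h_{k+1}=\lambda f_{k+1}.$$
With (4.2), these give $f_j\tilde S_kW_k=f_jS_{j+1}W_k$ for $j=k,k+1$. On the other hand, differentiating $f_jW_k=0$ and using (4.4) gives $f_j\dot W_k=f_jA_{j+1}W_k$. Therefore $\dot W_k-\tilde A_kW_k$ is annihilated by $f_k$ and $f_{k+1}$, and is a multiple of $W_k$. This is equation (4.3) for $T(P)$. ∎

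## 5 Singularities and closed gaps

By Proposition 4.1, the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ acts analytically on $\mathcal C_n$. Let $\Sigma_k$ be the set of points at which its orbits have dimension $d-k$. The next result is the counterpart of the corank theorem of [4], and it too is proved by examining the commutant of the Lax matrix.

**Theorem 5.1.** *An element $\theta\in\mathbb T^d$ fixes the class of $P$ if and only if $\theta_m=0$ for every open gap $J_m$. Thus $\Sigma_k$ consists of the polygons with exactly $k$ closed gaps.*

*Proof.* Suppose that $J_m$ is closed. Then $\mu_+-\mu_-$ is holomorphic in $U_m$, with one simple zero. By Theorem 3.1, the numerator in (4.1) vanishes there too. So $S_k$ is holomorphic in $U_m$. It follows that $A_k=0$ if $m\ne0$, and $A_k=\pi iS_k(1)$ if $m=0$. The last matrix is a function of $G$, independent of $k$. In both cases $X_m$ vanishes at the class of $P$.

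For the converse, let $\Gamma$ be the compact Riemann surface of the eigenvalues of $M$. It is a three-sheeted cover of the sphere. We first show that the part $\Gamma^{\rm out}$ lying outside the discs is connected. Consider the component containing the branch $w_0$. It has more than one sheet, since $w_0$ is not rational. It is invariant under complex conjugation, which exchanges the other two sheets over the real points of $\partial U_0$. So it contains all three. It follows that $\Gamma$ is connected as well.

Now suppose that $\varphi_\theta(P)=C^{-1}P$, with $C\in SL_3(\mathbb R)$. Then $g^{-1}Mg=C^{-1}MC$, so $gC^{-1}$ commutes with $M$. Its eigenvalues on the eigenlines of $M$ define a function $\chi$ on $\Gamma$, cut along the lifted contours. Since $g$ and $g^{-1}$ are bounded, so are $\chi$ and $1/\chi$. The singularities of $\chi$ over $0$, $1$, $\infty$ and the zeros of $D$ are therefore removable.

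By (4.6), $\chi$ jumps across $\partial U_m$ by the factors $e^{\pm\pi i\theta_m}$ on the sheets $\mu_\pm$, and does not jump on the sheet $\mu_0$. Hence $\log|\chi|$ is harmonic on all of $\Gamma$, and is constant. So $\chi$ is locally constant, and takes a single value on $\Gamma^{\rm out}$.

If $J_m$ is open, its ends are branch points, which join the sheets $\mu_\pm$ inside $U_m$. Therefore $e^{\pi i\theta_m}=e^{-\pi i\theta_m}$, and $\theta_m\in\mathbb Z$. ∎

The regular polygon is the unique minimum of $F$, so it is fixed by $\mathbb T^d$. Hence all of its gaps are closed, say $J_m=\{\lambda_m\}$. By symmetry $G$ is a scalar on $E$, so $\lambda_0=1$.

Following [4], we use the degenerate blocks as coordinates. At $P_0$, the matrix $S$ is holomorphic near $\lambda_m$ and imaginary on the real axis. For $(\lambda,P)$ near $(\lambda_m,P_0)$, we can therefore choose a complex-conjugate pair of basis vectors for $E\otimes\mathbb C$, depending analytically on $(\lambda,P)$, which diagonalise $N^E$ when $P=P_0$. In this basis the traceless part of $N^E$ is
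$$\begin{pmatrix}i\kappa&b\\\bar b&-i\kappa\end{pmatrix},\qquad\kappa\in\mathbb R,\quad b\in\mathbb C.\tag{5.1}$$
Its discriminant is $4(|b|^2-\kappa^2)$. At $P_0$ we have $b=0$ for all $\lambda$, and $\partial_\lambda\kappa\neq0$ at $\lambda_m$, because the zero of $D$ is exactly double. Let $b_m$ denote the differential of $b(\lambda_m,\cdot)$ at $P_0$. Since $N^E(\lambda_m,P_0)$ is a scalar, $b_m$ vanishes on infinitesimal projective transformations.

For $n$ even we also need two functions on $\mathcal C_n$,
$$y_1=\sum_k(-1)^k\log\frac{\alpha_k}{\gamma_k},\qquad y_2=\sum_k(-1)^k\log\frac{\beta_k}{\delta_k}.\tag{5.2}$$
Up to sign, $y_1$ and $y_2$ are the logarithms of the ratios of the two multipliers of the equations (2.9). So $y_1^2$ and $y_2^2$ are determined by the characteristic polynomial of $M$. By continuity, $y=(y_1,y_2)$ is invariant under $\mathbb T^d$. By analyticity, $y_i\circ T=\pm y_i$ with a fixed sign, so $y$ is invariant under $T^2$. For $n$ odd, $y$ is to be omitted in what follows.

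**Proposition 5.1.** *The map $((b_m),dy)$ is an isomorphism from the tangent space of $\mathcal C_n$ at $P_0$ onto $\mathbb C^d\times\mathbb R^{2e-2}$.*

*Proof.* Both spaces have dimension $2n-8$, so it suffices to prove surjectivity. Dots now denote first-order variations.

Let $m\ne0$, $j=|m|+2$ and $z=\sqrt{\lambda_m}$. At $P_0$, equation (2.8) has constant coefficients and rotation number $j$. So its solutions are spanned by $\zeta^k$ and $\bar\zeta^k$, with $\arg\zeta=\pi j/n$. The third characteristic root of (2.7) is real. Variation of constants in (2.7) shows that, up to conjugation and a nonzero factor, $b_m$ equals
$$\sum_k\big(\dot\alpha_k-z\zeta\dot\beta_k+\zeta^2\dot\gamma_k-z\zeta^3\dot\delta_k\big)e^{ijk\tau}.\tag{5.3}$$

For $3\le j\le n/2$, consider any real variation of the four coefficients consisting of the Fourier modes $\pm j$. It is realised by a variation of the polygon. Indeed, the linearisation of (2.1) is solvable for $\dot V_k$ if its inhomogeneous term has no modes $0,\pm1$. That term contains only the modes $\pm j$ and $\pm j\pm1$.

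If $j<n/2$, such a variation is specified by four complex amplitudes. On these, $b_m$ and $b_{-m}$ are given by the linear forms
$$(1,-z\zeta,\zeta^2,-z\zeta^3)\qquad\text{and}\qquad(1,-z'\zeta',\zeta'^2,-z'\zeta'^3),$$
where the primed quantities belong to $-m$. Proportionality would force $z^2=z'^2$, whereas $\lambda_m\neq\lambda_{-m}$. So $(b_m,b_{-m})$ takes every value in $\mathbb C^2$. Meanwhile $dy$ and the other $b_{m'}$ with $m'\ne0$ vanish. If $j=n/2$, then $dy$ takes every value in $\mathbb R^2$, while the $b_m$ with $m\ne0$ vanish.

It remains to prescribe $b_0$. In complex coordinates indexed by $0,+,-$, take
$$V_k=(1,e^{i\phi_k},e^{-i\phi_k})^t,\qquad\phi_k=k\tau+\operatorname{Re}(\epsilon e^{-2ik\tau}).$$
To first order in $\epsilon$, the coefficients change only in the modes $\pm2$. So $dy$ and the $b_m$ with $m\neq0$ vanish. Put $u_k=\frac12(\phi_{k+1}+\phi_{k-1})$ and $u_k'=\frac12(\phi_{k+1}-\phi_{k-1})$. From (2.3) and (2.5),
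$$G_{+-}=\sum_k\frac{e^{i(\phi_k+u_k)}}{2\big(\cos(\phi_k-u_k)-\cos u_k'\big)}=\frac{in\cos\tau\,(1+2\cos\tau)}{2(1-\cos\tau)}\,\epsilon+O(|\epsilon|^2).$$
The linear term is $b_0$, up to conjugation and a nonzero factor. It does not vanish for $n\ge5$. ∎

We can now describe the dynamics on the whole of $\mathcal C_n$.

**Theorem 5.2.** *There is an analytic diffeomorphism*
$$\Phi=(q,x):\mathcal C_n\to\mathbb C^d\times\mathbb R^{2e-2},\qquad\Phi(P_0)=0,$$
*with the following properties.*

*(i) The torus acts by $q_m\mapsto e^{2\pi i\theta_m}q_m$ and $x\mapsto x$. The coordinate $q_m$ vanishes exactly when $J_m$ is closed.*

*(ii) The map $T^e$ acts by*
$$q_m\mapsto e^{i\omega_m}q_m,\qquad x\mapsto x,\tag{5.4}$$
*where the $\omega_m$ are real analytic functions which depend only on $x$ and the moduli $|q_{m'}|$.*

*Proof.* We first linearise the action. Use the coordinates of Proposition 2.1, centred at $P_0$. By strict convexity, $\log F$ has positive derivative along the radial vector field away from the origin. Let $Y_0$ be the average of this field over $\mathbb T^d$. Then $Y_0$ is analytic and invariant, and it vanishes at the origin with linear part $I$. As $F$ is invariant, $Y_0\log F>0$ away from the origin.

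The field $Y=Y_0/(1+Y_0\log F)$ has the same properties, and in addition $Y\log F<1$. Since $F$ is proper, the flow $\Psi_t$ of $Y$ is complete, and every trajectory tends to the origin as $t\to-\infty$.

On a small complex ball about the origin, $Y(u)=u+O(|u|^2)$. It follows that $|\Psi_{-t}(u)|\le Ce^{-t}|u|$ for $t\geq0$, and that $\frac{d}{dt}\big(e^t\Psi_{-t}(u)\big)=O(e^{-t}|u|^2)$. So
$$\Phi(u)=\lim_{t\to\infty}e^t\Psi_{-t}(u)\tag{5.5}$$
converges uniformly on the ball, to a holomorphic map with linear part $I$. The relation $\Phi=e^t\,\Phi\circ\Psi_{-t}$ extends it to an analytic local diffeomorphism on all of $\mathcal C_n$. The same relation shows that it is a bijection onto the tangent space at $P_0$. Since $\varphi_\theta$ commutes with $\Psi_t$, (5.5) gives $\Phi\circ\varphi_\theta=d\varphi_\theta(P_0)\circ\Phi$. We identify the tangent space with $\mathbb C^d\times\mathbb R^{2e-2}$ by Proposition 5.1.

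Next we determine the linear action. Let $L_m$ be the squared length of $J_m$. It is a symmetric function of the two zeros of $D$ in $U_m$, and hence analytic. It is invariant under $\mathbb T^d$ and $T$. By (5.1),
$$L_m=c_m|q_m|^2+O(|(q,x)|^3),\quad c_m>0,\qquad y=x+O(|(q,x)|^2).\tag{5.6}$$
So the linear action preserves $x$ and each $|q_m|$, and multiplies each $q_m$ by a character.

Near $P_0$, the gap $J_m$ is closed exactly when $\kappa=b=0$ for some $\lambda$ near $\lambda_m$. By the implicit function theorem, this defines a submanifold tangent to $\{q_m=0\}$. By Theorem 5.1 it is fixed pointwise by the $m$th circle, which therefore acts on $q_m$ alone. The same theorem says that this circle acts freely wherever $J_m$ is open. So its weight on $q_m$ is $\pm1$, and we conjugate $q_m$ if necessary. Its fixed set $\{q_m=0\}$ is then exactly the set where $J_m$ is closed. This proves (i).

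Near the origin, an invariant analytic function is an analytic function of $x$ and the $|q_m|^2$. By (5.6), the map $((|q_m|^2),x)\mapsto((L_m),y)$ has an invertible derivative at $0$. Now $T^e$ fixes $P_0$ and preserves the $L_m$ and $y$. So it preserves the $|q_m|^2$ and $x$ near the origin. By analyticity it does so everywhere.

Finally, $T$ commutes with the torus, so $q_m\circ T^e$ transforms by the same character as $q_m$. Expanding in powers of $q_m$ and $\bar q_m$ along $\{q_m=0\}$, we see that $(q_m\circ T^e)/q_m$ is analytic. It is invariant and has modulus one. As $\mathcal C_n$ is simply connected, it can be written as $e^{i\omega_m}$, with $\omega_m$ analytic and invariant. ∎

**Corollary 5.1.** *Every point of $\mathcal C_n$ lies on an embedded analytic torus on which $T^e$ acts as a translation. The dimension of the torus is the number of open gaps. In particular, every point is recurrent under $T$. The set $\Sigma_k$ is a submanifold of codimension $2k$ with $\binom dk$ components, and the torus acts transversally to it by rotations.*

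## 6 Collapse and projective transformations

We now return from $\mathcal C_n$ to polygons in the plane. By Proposition 4.1, the set
$$\mathcal T(P)=\{\varphi_\theta(P):\theta\in\mathbb R^d/2\mathbb Z^d\}\subset\mathcal P_n$$
is a compact torus of convex polygons, all of which have the same matrix $G$.

Let $p$ be the eigenvector of $G$ for $\mu_0(1)$. Choose the affine chart whose origin is $p$ and whose line at infinity is given by the corresponding left eigenvector. By Proposition 2.3, every convex polygon with this matrix $G$ lies in the chart and contains the origin in its interior. This includes all the $T^j(P)$. Since these shrink to a point [14], that point is $p$, as was found by Glick [5].

**Theorem 6.1.** *For every convex polygon $P$ there exist $\theta\in\mathbb R^d$ and a projective transformation $C$ such that*
$$T^{ej}(P)=C^j\varphi_{j\theta}(P)\qquad\text{for all }j\ge0.\tag{6.1}$$
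*The transformation $C$ commutes with $G$, and is linear in the chart above, with spectral radius less than one. There are discs $\Delta\subset\Delta'$ centred at $p$ such that, for the filled polygons,*
$$C^j\Delta\subset T^{ej}(P)\subset C^j\Delta'\qquad\text{for all }j\ge0.\tag{6.2}$$

*Proof.* By Theorem 5.2, $T^e(P)$ and $\varphi_\theta(P)$ are projectively equivalent for $\theta=\omega/2\pi$. Write $T^e(P)=C\varphi_\theta(P)$. The maps $T$, $C$ and $\varphi_\theta$ commute on $\mathcal P_n$, so (6.1) follows by induction.

The polygons $T^e(P)$ and $\varphi_\theta(P)$ have the same matrix $G$, so $CGC^{-1}=G$. Since $\mu_0(1)$ is simple, $C$ preserves the origin and the line at infinity. By compactness, all the polygons of $\mathcal T(P)$ contain some disc $\Delta$ and are contained in some disc $\Delta'$. This gives (6.2). Finally, $C^j\Delta$ shrinks to $p$, so the spectral radius of $C$ in the chart is less than one. ∎

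We note that, by (6.2), the diameter and area of $T^{ej}(P)$ lie between constant multiples of $\|C^j\|$ and $|\det C|^j$ respectively. Here $C$ is regarded as a linear map of the chart. For $n$ even, the odd iterates are given by (6.1) with $P$ replaced by $T(P)$, and with the same $C$ and $\theta$.

## 7 Discussion

On convex polygons, the singularities of the pentagram map are the closed gaps of its Lax matrix, and all of them are elliptic. As a result, the invariant tori fit together like those of $d$ harmonic oscillators, with the regular polygon as equilibrium and with two further parameters when $n$ is even. No exceptional set remains in the statements of recurrence and quasiperiodicity. In the plane, each orbit differs from a quasiperiodic one by the powers of one projective transformation.

We have shown that the spectral invariants, together with $y$, separate the tori near the regular polygon. We have not addressed whether they do so globally, nor whether the frequency map $\omega$ is nondegenerate. It would also be interesting to know whether the maps defined by longer diagonals have invariant regions on which the count of Section 3 can be carried out.
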